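# Counting cubic and quartic points in the projective plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Manin–Peyre conjecture over $\mathbb Q$, in its thin set form, for the Hilbert schemes of three and of four points in $\mathbb P^2$. That is, we find the asymptotic number of cubic and quartic points of bounded height which lie on no rational line and have full Galois group. For cubic points it suffices to count one field at a time. For quartic points this gives two thirds of the answer; the last third comes from fields of large discriminant, and we obtain it by counting pencils of conics.

## 1. Introduction

Over a number field $K$ of discriminant $\pm D$, the plane has asymptotically $\mathfrak s_KB^3$ points of height at most $B$, where Schanuel's constant $\mathfrak s_K$ is roughly $1/D$ [Scha]. Adding these up over quadratic fields suggests that the number of quadratic points grows like $B^3\log B$. Schmidt proved this [Schm], and Le Rudulier explained the answer: a point of degree $n$ is a rational point of the Hilbert scheme $\mathrm{Hilb}^n=\mathrm{Hilb}^n(\mathbb P^2)$, whose Picard rank is two.

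To be precise, let $x\in K^3$ be nonzero, and let $\mathfrak a_x$ be the fractional ideal generated by its coordinates. Put
$$H(x)=\frac{1}{N\mathfrak a_x}\prod_{\sigma:K\to\mathbb C}\|\sigma x\|,$$
with the Euclidean norm. This defines the height of a closed point of $\mathbb P^2$, computed over its residue field, and extends multiplicatively to zero-cycles. Then $H^3$ is an anticanonical height on $\mathrm{Hilb}^n$. The conjecture of Manin and Peyre [FMT, Pe1, Pe2] predicts that, outside some thin set, the number of rational points with $H\le B$ is asymptotic to an explicit multiple of $B^3\log B$.

**Theorem 1** [Schm, LR]. *The Manin–Peyre conjecture holds over $\mathbb Q$ for $\mathrm{Hilb}^2$, with the height defined by the maximum norm.*

To our knowledge no case with $n\ge3$ has been established. A single rational line already carries $\gg B^{n+1}$ points of degree $n$ [MV], so counts of all points of given degree, such as those in [Gao, Wi, Gu], cannot detect the predicted term. We are left with the question: *how many points remain once the lines are removed?*

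Call $z\in\mathrm{Hilb}^n(\mathbb Q)$ **generic** if it is a closed point which lies on no line and whose residue field is an $S_n$-field, meaning a field of degree $n$ whose Galois closure has group $S_n$. Let $N_n(B)$ be the number of generic $z$ with $H(z)\le B$.

**Theorem 2.** *As $B\to\infty$,*
$$N_3(B)\sim\frac{10\pi^3}{9}\prod_p\Big(1-\frac1p\Big)^2\frac{\#\mathrm{Hilb}^3(\mathbb F_p)}{p^6}\cdot B^3\log B,$$
$$N_4(B)\sim\frac{19\pi^4}{12}\prod_p\Big(1-\frac1p\Big)^2\frac{\#\mathrm{Hilb}^4(\mathbb F_p)}{p^8}\cdot B^3\log B .$$
*The non-generic points form a thin set, and these are the constants predicted by Peyre. Thus the Manin–Peyre conjecture holds for $\mathrm{Hilb}^3$ and $\mathrm{Hilb}^4$ over $\mathbb Q$, with the height $H^3$.*

The point counts here are palindromic polynomials in $p$, with coefficients $1,2,5,6,5,2,1$ and $1,2,6,10,13,10,6,2,1$ respectively [ES].

Section 2 computes the predicted constant in terms of a Tamagawa number $\tau$. In Section 3 we make Schanuel's theorem uniform in the field. Once collinear points are discarded, it holds as soon as $B$ is a little larger than $\sqrt D$. In Section 4 we sum over fields and find that those with $D\le B^2$ contribute essentially $\frac{\tau}{3}B^3\log B$. No other cubic field has a generic point of height at most $B$, so this settles $n=3$.

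Quartic fields contribute until $D$ reaches $B^3$, and for $D>B^2$ the lattice point count over an individual field breaks down. In Section 5 we attach to a quartic point an ideal, which gives upper bounds of the correct order for all $D$. We also attach to it the pencil of conics through it. The resultant of this pencil has a content $c(z)$, which is usually comparable to $B^3/D$. Section 6 counts the points by their content.

**Theorem 3.** *Let $n=4$ and $0<\gamma<1/2$. The number of generic $z$ with $H(z)\le B$ and $c(z)\le B^{1-\gamma}$ is asymptotic to $(1-\gamma)\frac{\tau}{6}B^3\log B$.*

The two methods thus stop at the same place, $D=B^2$, from opposite sides. We join them in Section 7. We obtain no error term, and no result for $n\ge5$.

Several other works bear on this one. Mânzăţeanu [Ma] proves the analogue of Theorem 1 over function fields, computes Peyre's constant there for all $n$, and draws consequences from the conjecture for $n\ge3$. Other heights on $\mathrm{Hilb}^2$ are treated in [KT]. The link between counting points on symmetric powers and counting fields is discussed in [Ya, ESZ], and its local counterpart in [WY]. Our use of ideals of small norm to control torus orbits in the cusp is as in [ELMV]. The averaging of residues follows the approach of Cho and Kim [CK2], and the sieve in Section 6 is Ekedahl's [Ek]. Pairs of conics are also the basis of Bhargava's count of quartic fields [Bh], which we use as an input.

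**Notation.** Throughout, $n\in\{3,4\}$ and $K$ is an $S_n$-field. It has absolute discriminant $D$, signature $(r_1,r_2)$ and different $\mathfrak d$, and $\mathrm{res}_K$ is the residue of $\zeta_K$ at $1$. Note that $K$ has no proper subfield other than $\mathbb Q$ and no nontrivial automorphism. We give $K_{\mathbb R}=K\otimes\mathbb R$ the norm $(\sum_\sigma|\sigma y|^2)^{1/2}$, so an ideal $\mathfrak a$ has covolume $\sqrt D\,N\mathfrak a$. The number $\epsilon>0$ is arbitrarily small. Implied constants may depend on $\epsilon$ and $\gamma$.

Let $\Lambda\subset\mathbb R^m$ be a lattice with successive minima $\lambda_i$. We use the following standard facts.

* **(L1)** We have $\prod\lambda_i\asymp\operatorname{covol}\Lambda$ and $\lambda_i(\Lambda)\lambda_{m+1-i}(\Lambda^\vee)\asymp1$. In a reduced basis, vectors of length at most $r$ have $i$-th coordinate $O(r/\lambda_i)$. Their number is $\asymp\prod\max(1,r/\lambda_i)$.
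* **(L2)** [Da] Let $\mathcal R$ be a semialgebraic set of bounded complexity in the ball of radius $r\gg\lambda_m$. Any translate of $\Lambda$ has $(\operatorname{vol}\mathcal R+O(r^{m-1}\lambda_m))/\operatorname{covol}\Lambda$ points in $\mathcal R$.

**Glossary.**

| | |
|---|---|
| $\tau_v,\ \tau$ | local and global Tamagawa numbers (Section 2) |
| $A_K(y)$ | number of integral ideals of $K$ of norm at most $y$ |
| $\mathfrak b,\ m,\ k,\ \psi$ | invariants of a quartic point (Section 5.1) |
| $\Pi,\ F,\ c$ | its pencil of conics, the resultant, and the content (Section 5.2) |
| $L(d,\ell)$ | lattice of conics divisible by $\ell$ modulo $d$ (Section 6.2) |

## 2. The expected constant

The variety $\mathrm{Hilb}^n$ is smooth, projective and rational. Its Picard group has basis $\mathcal H,\mathcal E/2$, where $\mathcal H$ is the class of subschemes meeting a line and $\mathcal E$ is the nonreduced locus [Fo]. The anticanonical class $3\mathcal H$ is big and nef. The effective cone is spanned by $\mathcal E$ and $\mu\mathcal H-\mathcal E/2$, with $\mu=1$ for $n=3$ and $\mu=3/2$ for $n=4$ [ABCH]. Hence Peyre's factors are
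$$\alpha=\int_0^\infty\mu t\,e^{-3t}dt=\frac\mu9,\qquad\beta=1 .$$

Write the points of a reduced affine subscheme as $x_i=(1,a_i,b_i)$, and put $\omega=\bigwedge_i da_i\wedge db_i$. The Tamagawa measure at a place $v$ is
$$d\tau_v=|\omega|_v\Big/\prod_i\|x_i\|_v^3,$$
with the maximum norm at finite places. Let $\tau_v$ be its total mass, and put $\tau=\tau_\infty\prod_p(1-1/p)^2\tau_p$. Since the anticanonical height is $H^3$, the prediction is
$$N_n(B)\sim\alpha\tau B^3\log B^3=\frac{\mu\tau}{3}B^3\log B.\tag{1}$$

**Lemma 4.** *With $A$ running over étale $\mathbb Q_p$-algebras of degree $n$, and $D_A$ the norm of the discriminant,*
$$\tau_p=\frac{\#\mathrm{Hilb}^n(\mathbb F_p)}{p^{2n}}=\sum_A\frac{1}{\#\mathrm{Aut}(A)\,D_A}\frac{\zeta_A(1)}{\zeta_A(3)},\qquad
\tau_\infty=\sum_{r_1+2r_2=n}\frac{(2\pi)^{r_1}(2\pi^2)^{r_2}}{r_1!\,r_2!\,2^{r_2}} .$$

*Proof.* The form $\omega$ generates the canonical bundle of $\mathrm{Hilb}^n(\mathbb A^2)$ over $\mathbb Z$. The metric at $p$ is therefore that of the smooth model, and the first equality is Weil's formula.

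Up to measure zero, the subschemes with algebra $A$ form $\mathbb P^2(A)/\mathrm{Aut}(A)$. In coordinates given by an integral basis of $A$, the form $\omega$ is $\pm\operatorname{disc}A$ times the standard form. The plane over a local field with residue field $\mathbb F_q$ has volume $1+q^{-1}+q^{-2}$. This gives the second equality.

At infinity the same argument applies, with $\int_{\mathbb R^2}(1+|w|^2)^{-3/2}=2\pi$ and $4\int_{\mathbb C^2}(1+|w|^2)^{-3}=2\pi^2$. ∎

So $\tau_\infty=10\pi^3/3$ for $n=3$ and $\tau_\infty=19\pi^4/6$ for $n=4$, and the formulas of Theorem 2 are exactly (1).

A non-generic point is nonreduced, or collinear, or lifts to a rational point of $(\mathbb P^2)^n/G$ for a proper subgroup $G\subset S_n$. Hence the non-generic points form a thin set. It remains to prove (1).

## 3. Points over a single field

The generic points with residue field $K$ correspond bijectively to the points of $\mathbb P^2(K)$ whose coordinates are linearly independent over $\mathbb Q$. Let $N_K(B)$ count those of height at most $B$. Schanuel's constant for our norm [MV, Pe1] is
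$$\mathfrak s_K=\frac{(2\pi)^{r_1}(2\pi^2)^{r_2}}{3D}\,\frac{\mathrm{res}_K}{\zeta_K(3)} .$$

Let $\mathcal A$ be the group of elements of norm one in $\prod_{v\mid\infty}\mathbb R_{>0}$, with a Haar measure depending only on the signature. Let $\mathcal L_K$ be the space of pairs $(\mathfrak a,t)$, where $\mathfrak a$ runs over representatives of the ideal classes and $t$ runs over $\mathcal A$ modulo absolute values of units. Its mass is $\asymp\mathrm{res}_K\sqrt D\ll D^{1/2+\epsilon}$. To such a pair we attach the unimodular lattice
$$\Lambda=t\mathfrak a/(\sqrt D\,N\mathfrak a)^{1/n}\subset K_{\mathbb R}.$$
It is well defined up to multiplication by elements of modulus one at every place, which affects nothing below.

**Lemma 5.** *For $0\le j<n$ we have $\int_{\mathcal L_K}\lambda_n(\Lambda)^j\ll D^{1/2+\epsilon}$.*

*Proof.* Duality preserves $\mathcal L_K$ with its measure, by $(\mathfrak a,t)\mapsto((\mathfrak{ad})^{-1},t^{-1})$. By (L1) it suffices to show that, for $u\ll1$, the set where $\lambda_1\le u$ has mass $O(u^nD^{1/2+\epsilon})$.

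This mass is at most the integral of the number of nonzero vectors of length at most $u$. Nonzero elements $\xi\in\mathfrak a$ modulo units correspond to integral ideals $\mathfrak c=\xi\mathfrak a^{-1}$, and the corresponding vector of $\Lambda$ has algebraic norm $\pm N\mathfrak c/\sqrt D$. It can have length at most $u$ only if $N\mathfrak c\le y:=u^n\sqrt D$, and then it does so for a set of $t\in\mathcal A$ of measure $O((1+\log(y/N\mathfrak c))^{n-1})$. By the divisor bound, the sum over $\mathfrak c$ is $O(yD^\epsilon)$. ∎

**Proposition 6.** *For $B\ge\sqrt D$,*
$$N_K(B)=\mathfrak s_KB^3+O\Big(B^3D^{-1+\epsilon}\big(\sqrt D/B\big)^{1/n}\Big).$$
*If $n=3$, then moreover $N_K(B)\ll\mathfrak s_KB^3$, and $N_K(B)=0$ for $B<\sqrt D$.*

*Proof.* Let $\widetilde N(B)$ count, modulo $K^\times$, the pairs $(\mathfrak a,x)$ where $x\in\mathfrak a^3$ has independent coordinates and $\prod\|\sigma x\|\le B\,N\mathfrak a$. Then
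$$\widetilde N(B)=\sum_{\mathfrak e}N_K(B/N\mathfrak e),\tag{2}$$
the sum being over integral ideals. Put $r=(B/\sqrt D)^{1/n}$ and
$$\Omega=\Big\{x\in K_{\mathbb R}^3:\ \prod_\sigma\|\sigma x\|\le1,\ \ \|\sigma x\|\le2\|\sigma'x\|\text{ for all }\sigma,\sigma'\Big\}.$$
Let $I(\Lambda,r)$ be the number of independent triples in $\Lambda^3\cap r\Omega$. If all $\sigma x\ne0$, the measure of the set of $t\in\mathcal A$ for which $tx$ satisfies the second condition does not depend on $x$. Unfolding therefore gives
$$\widetilde N(B)=\kappa\int_{\mathcal L_K}I(\Lambda,r),$$
where $\kappa$ depends only on the signature.

Put $\eta=\lambda_n/r$. Suppose $\eta\le1$. By (L1), a proper subspace contains $O(r^n\eta)$ lattice vectors of length $O(r)$, so there are $O(r^{3n}\eta)$ dependent triples. By (L2), $I=r^{3n}(\operatorname{vol}\Omega+O(\eta))$.

Suppose $\eta>1$. Then $I=0$ unless $\lambda_3\ll r$. In that case (L1) gives $I\ll r^9$ for $n=3$, and $I\ll r^{12}\eta^3$ for $n=4$.

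Integrating with Lemma 5, we find for all $B>0$ that
$$\widetilde N(B)=\widetilde{\mathfrak s}B^3+O\big(B^3D^{-1+\epsilon}(r^{-1}+(n-3)r^{-3})\big),$$
with $\widetilde{\mathfrak s}$ independent of $B$. Möbius inversion in (2) gives the asserted formula with constant $\widetilde{\mathfrak s}/\zeta_K(3)$, because $\sum N\mathfrak e^{-3+3/n}\ll1$. For fixed $K$ and $B\to\infty$, the same computation without the independence condition has the same main term. So the constant is $\mathfrak s_K$.

For $n=3$ we have seen that $I\ll r^9$ always, so $N_K(B)\le\widetilde N(B)\ll\mathfrak s_KB^3$. Finally, independent coordinates satisfy $\sqrt D\,N\mathfrak a_x\le|\det(\sigma x)|\le\prod\|\sigma x\|$, so $H(x)\ge\sqrt D$. ∎

## 4. Sums over fields

We need two known results. Put $w_p=\sum_A(\#\mathrm{Aut}(A)D_A)^{-1}$, with $A$ as in Lemma 4. We regard the terms of this sum, divided by $w_p$, as probabilities.

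**Theorem 7** ([DH, TT] for $n=3$; [Bh, BBP] and [CK1, Thm. 7.1] for $n=4$). *There are constants $a,\theta>0$ with the following property. Fix a signature and a squarefree $q$. At each $p\mid q$ fix a splitting type, ramified or not, of probability $\delta_p$. The number of $S_n$-fields with these data and $D\le X$ is*
$$C_{r_1,r_2}X\prod_{p\mid q}\delta_p+O(q^aX^{1-\theta}),\qquad C_{r_1,r_2}=\frac{1}{2\,r_1!\,r_2!\,2^{r_2}}\prod_p\Big(1-\frac1p\Big)w_p .$$

The function $L_K=\zeta_K/\zeta$ is entire and automorphic. The zero density estimate of Kowalski and Michel [KM], applied to these families as in [CK2, §4.1], gives the following.

**Theorem 8.** *There is $\eta>0$ such that, for all but $O(X^{1/2})$ of the $S_n$-fields with $X<D\le2X$, the function $L_K$ has no zero with $\Re s\ge1-3\eta$ and $|\Im s|\le(\log X)^3$.*

Call these fields *regular*. The Borel–Carathéodory and three circles theorems show that for a regular field
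$$L_K(s)\ll X^\epsilon\qquad(\Re s\ge1-\eta,\ |\Im s|\le(\log X)^2).\tag{3}$$

**Lemma 9.** *We have*

(a) $\displaystyle\sum_{D\le X}\mathfrak s_K\sim\frac\tau6\log X$;

(b) $\displaystyle\sum_{X<D\le2X}A_K(y)\ll Xy$, *uniformly for $X,y\ge1$.*

*Proof.* Fix a signature. Let $G_K(s)=\sum g_K(j)j^{-s}$ be one of $\zeta_K(s)$, $L_K(s)$, $L_K(s)/\zeta_K(s+2)$. Then $g_K(j)\ll j^\epsilon$, and it depends only on the splitting types of the primes dividing $j$. By Theorem 7,
$$\sum_{X<D\le2X}g_K(j)=C_{r_1,r_2}\bar g(j)X+O(j^{a+1}X^{1-\theta}),\tag{4}$$
where the expectation $\bar g$ is multiplicative. A random permutation has one fixed point on average, and ramification has probability $O(1/p)$. So $\bar g(p)=1+O(1/p)$ for $\zeta_K$, and $\bar g(p)=O(1/p)$ in the other two cases. Put $y_0=X^{\theta/(2a+4)}$. The errors in (4), summed over $j\le y_0$, are $O(X^{1-\theta/2})$.

Let $G_K$ be one of the last two series. For regular $K$, Mellin inversion and (3) give
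$$G_K(1)=\sum_{j\le y_0}\frac{g_K(j)}{j}e^{-j/\sqrt{y_0}}+O(X^\epsilon y_0^{-\eta/2}).$$
Here the part of the contour with large imaginary part is negligible, by convexity and the decay of $\Gamma$. For the other fields, $G_K(1)$ and the sum are both $O(X^\epsilon)$. Hence
$$\sum_{X<D\le2X}G_K(1)\sim C_{r_1,r_2}X\sum_j\frac{\bar g(j)}j .$$
In particular $\sum\mathrm{res}_K\ll X$. For $G_K(1)=\mathrm{res}_K/\zeta_K(3)$, the Euler factor of the last series is the expectation of $(1-1/p)\zeta_A(1)/\zeta_A(3)$. By Lemma 4 this is $(1-1/p)\tau_p/w_p$. Partial summation, followed by the sum over signatures, gives (a).

For $y\le y_0$, part (b) follows from (4) for $\zeta_K$, since $\sum_{j\le y}\bar g(j)\ll y$. For $y>y_0$, bound $A_K(y)$ by a constant times $\sum_{\mathfrak c}e^{-N\mathfrak c/y}$ and shift the contour. For regular $K$, (3) gives $A_K(y)\ll(\mathrm{res}_K+1)y$. For the other fields, convexity gives $A_K(y)\ll X^\epsilon y$. Summing proves (b). ∎

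**Corollary 10.** *For $0<\gamma<1$, the number of generic points with $H\le B$ and $D\le B^{2-\gamma}$ is asymptotic to $(2-\gamma)\frac\tau6B^3\log B$.*

*Proof.* Sum Proposition 6 and use Lemma 9(a). By Theorem 7 the errors add up to $O(B^{3-\gamma/2n+\epsilon})$. ∎

*Proof of Theorem 2 for $n=3$.* By Proposition 6 and Lemma 9(a), the fields with $D>B^{2-\gamma}$ contribute $O((\gamma+o(1))B^3\log B)$, with an absolute constant. Let $\gamma\to0$ in Corollary 10. ∎

## 5. The ideal and the pencil of a quartic point

From now on $n=4$.

### 5.1 The ideal

Let $z$ be generic, with coordinates $x\in K^3$. They span a hyperplane of $K$. After scaling by $K^\times$ we may assume that it is the trace zero hyperplane. After scaling by $\mathbb Q^\times$ we may also assume that $\mathfrak a=\mathfrak a_x$ has $\operatorname{Tr}\mathfrak a=\mathbb Z$. This determines $x$ up to sign, and $\mathfrak b=\mathfrak{ad}$ is an integral ideal.

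The lattice $\Gamma=\mathfrak a\cap\ker\operatorname{Tr}$ has covolume $2\sqrt D\,N\mathfrak a$. Let $m$ be the index in $\Gamma$ of the span of the coordinates. Let $x_1,\dots,x_4\in\mathbb C^3$ be the conjugates of $x$; their sum is zero. Adjoining to the coordinates an element of $\mathfrak a$ of trace one shows that all four determinants $\det(x_i,x_j,x_l)$ have modulus $m\sqrt D\,N\mathfrak a$. In particular no three conjugates are collinear.

Let $\nu$ be the product of these determinants, and put
$$\psi=\frac{|\nu|}{\prod\|x_i\|^3},\qquad k=m^4N\mathfrak b .$$
Hadamard's inequality gives $\psi\le1$. Since $N\mathfrak b=D\,N\mathfrak a$,
$$k=\frac{|\nu|}{D\,N\mathfrak a^3}=\frac{\psi H^3}{D}.\tag{5}$$
Write $C=B^3/D$. If $H\le B$, then $N\mathfrak b\le k\le C$, and in particular $D\le B^3$.

**Lemma 11.** *The number of generic points with $H\le B$, field $K$ and ideal $\mathfrak b$ is $O((C/N\mathfrak b)^{4/5})$.*

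*Proof.* The ideal $\mathfrak b$ determines $\mathfrak a$ and $\Gamma$. Put $t_i=\|x_i\|$. Hadamard's inequality for the determinant omitting $x_i$ gives $t_i\le B/\sqrt D$. Also $\prod t_i\ge|\nu|^{1/3}\ge(D^2N\mathfrak a^4)^{1/3}$. Hence
$$\prod_i\frac{B}{\sqrt D\,t_i}\le(C/N\mathfrak b)^{4/3},$$
with every factor at least $1$. So $(t_i)$ lies in one of $O((1+\log(C/N\mathfrak b))^4)$ dyadic boxes.

Fix one box, with upper endpoints $T_i$. The coordinates of $x$ lie in the convex body $\{|\sigma_iy|\le T_i\}$. Its section by the trace zero hyperplane has volume
$$\ll\frac{\prod T_i}{\max T_i}\ll(B\,N\mathfrak a)^{3/4}.$$
If some $x$ occurs, then this section contains three independent vectors of $\Gamma$. By Blichfeldt's inequality the number of vectors of $\Gamma$ in it is then
$$\ll\frac{(B\,N\mathfrak a)^{3/4}}{\sqrt D\,N\mathfrak a}=(C/N\mathfrak b)^{1/4}.$$
Cube this and sum over the boxes. ∎

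Let $\mathrm{sq}(j)$ denote the squarefull part of $j$, the product of the $p^{v_p(j)}$ with $v_p(j)\ge2$.

**Definition 12.** A generic point with $H\le B$ is *$Y$-tame* if $N\mathfrak b\ge C/Y$ and $\mathrm{sq}(k)\le Y$.

By (5), a $Y$-tame point has $\psi\ge1/Y$.

**Proposition 13.** *There are $O(B^3)$ generic points with $H\le B$ and $X<D\le2X$. Of these, $O(Y^{-1/25}B^3)$ are not $Y$-tame. The implied constants are absolute. In particular $N_4(B)\ll B^3\log2B$.*

*Proof.* Let $Y_1\ge1$. By Lemmas 9(b) and 11, summed over dyadic values $y$ of $N\mathfrak b$, the number of points with $N\mathfrak b\le C/Y_1$ is
$$\ll\sum_{y\ll C/Y_1}Xy\,(C/y)^{4/5}\ll Y_1^{-1/5}B^3 .$$
Taking $Y_1=1$ gives the first claim.

Now take $Y_1=Y^{1/4}$, and consider a point which is not tame but has $N\mathfrak b>C/Y_1$. Then $m^4\le Y_1$. Since $\mathrm{sq}(ij)\le i^2\mathrm{sq}(j)$, we get $\mathrm{sq}(N\mathfrak b)>Y^{1/2}$. A field has $O(q^\epsilon A_K(C/q))$ ideals of norm at most $C$ whose norm has squarefull part $q$. Summing over $K$ and over squarefull $q>Y^{1/2}$ gives $O(Y^{-1/4+\epsilon}B^3)$ ideals. By Lemma 11, each accounts for $O(Y^{1/5})$ points. ∎

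### 5.2 The pencil

Identify integral ternary quadratic forms with $\mathbb Z^6$, with its Euclidean norm. For a pair $Q=(Q_1,Q_2)$ of forms in variables $\mathbf X$, put
$$F(Q)(u)=\operatorname{Res}(Q_1,Q_2,u\cdot\mathbf X).$$
This is a quartic form in $u$, and $F(gQ)=(\det g)^2F(Q)$ for $g\in GL_2$. Over any field, $F$ vanishes identically exactly when the two conics meet in an infinite set. Otherwise $F=\lambda\prod(u\cdot x_i)$, where the $x_i$ represent the points of intersection. We put $|F|_v=|\lambda|_v\prod\|x_i\|_v$, and omit $v$ when $v=\infty$. By Gauss's lemma, $|F|_p$ is the largest absolute value of a coefficient of $F$.

For generic $z$, let $\Pi\subset\mathbb Z^6$ be the primitive rank two lattice of conics through $z$. Let $c=c(z)$ be the content of $F(Q)$, for a basis $Q$ of $\Pi$. The norm form $\prod(u\cdot x_i)$ has content $N\mathfrak a$, so
$$H(z)=|F(Q)|/c(z).\tag{6}$$

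**Lemma 14.** *We have $k=\iota^2c$ for an integer $\iota$. Thus $c\le B^3/D$ whenever $H\le B$. For a $Y$-tame point, $c\ge B^3/(Y^2D)$ and $\mathrm{sq}(c)\le Y$.*

*Proof.* Let $x_1,\dots,x_4\in\mathbb C^3$ be in general position. Call a basis $Q$ of the conics through them *normalized* if
$$\det(Q_1,Q_2,q_1,\dots,q_4)=\det(q_j(x_i))$$
for all conics $q_1,\dots,q_4$. We claim that such a basis satisfies $F(Q)=\pm\nu\prod(u\cdot x_i)$.

Both sides are covariant under $SL_3$ and have degree $4$ in each $x_i$. So it suffices to check the claim for $e_1,e_2,e_3,(1,1,1)$. There the basis $X_0(X_1-X_2),\ X_1(X_0-X_2)$ is normalized up to sign. Its resultant is an integer multiple of $u_0u_1u_2(u_0+u_1+u_2)$, and is nonzero modulo every prime. This proves the claim.

Now evaluation at $x$ maps $\mathbb Z^6$ onto a subgroup of $\mathfrak a^2$ of some finite index $\iota$, with kernel $\Pi$. So a basis of $\Pi$ becomes normalized after a substitution whose determinant has modulus $\iota\sqrt D\,N\mathfrak a^2$. Comparing contents gives $\iota^2D\,N\mathfrak a^4c=|\nu|\,N\mathfrak a$. By (5) this is $k=\iota^2c$. The other assertions follow, since $\iota^2\le\mathrm{sq}(k)$. ∎

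We pair conics with symmetric matrices by $\langle S,Q\rangle=\sum_{i\le j}s_{ij}q_{ij}$. This identifies the dual of $\mathbb Z^6$ with the symmetric integer matrices.

**Lemma 15.** *Let $z$ be generic.*

(a) *Every nonzero element of $\Pi$ is a smooth conic.*

(b) *Every nonzero rational symmetric matrix orthogonal to $\Pi$ has rank at least two.*

(c) *If $S_1,S_2$ are two independent such matrices, then one of $S_1,\ S_2,\ S_1\pm S_2$ is nonsingular.*

*Proof.* The Galois group permutes the three singular members of the pencil transitively, which gives (a).

A rational matrix orthogonal to $\Pi$ is uniquely of the form $S=\sum\sigma_i(t)\,x_ix_i^{T}$ with $t\in K$. For $t\ne0$ it is the restriction of a nondegenerate quaternary form to a hyperplane, which gives (b).

By the Cauchy–Binet formula, $\det S$ is a nonzero constant times $N(t)\operatorname{Tr}(1/t)$. If $t,t'$ are independent over $\mathbb Q$, then $t/t'$ has four distinct conjugates. So the rational function $\sum_i(\sigma_it+w\,\sigma_it')^{-1}$ of $w$ has four distinct poles and is not zero. Hence $\det$ is a nonzero binary cubic form on the span of $S_1,S_2$, and it cannot vanish in four directions. ∎

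## 6. Counting pencils

Fix $0<\gamma<1/2$ and put $\delta=\gamma/20$.

### 6.1 Volumes

Let $V=\mathbb A^{12}$ be the space of pairs of conics. Let $\mathcal D\subset V(\mathbb R)$ be a semialgebraic, dilation invariant fundamental domain for $GL_2(\mathbb Z)$ on independent pairs. We take it to consist of reduced bases, so $|Q_1|\le|Q_2|$ are the minima of the lattice they span.

**Lemma 16.** *We have*
$$\operatorname{vol}\{Q\in\mathcal D:|F|\le\rho\}=\frac{\zeta(2)\tau_\infty}{6}\rho^3,\qquad
\int|F|_p^{-3}\,dQ=\Big(1-\frac1p\Big)\Big(1-\frac1{p^2}\Big)\tau_p,$$
*where the integral is over the $Q\in V(\mathbb Z_p)$ which are independent modulo $p$.*

*Proof.* Consider the smooth $\mathbb Z$-scheme of quadruples $x_i=(1,a_i,b_i)$ in general position, together with a basis $Q$ of their pencil. It is a $GL_2$-torsor over the space of quadruples, and it is étale over $V$. On it, $F=\lambda\prod(u\cdot x_i)$ with $\lambda$ a unit. So $dQ$ and $\lambda^3\omega\wedge dg/(\det g)^2$ are nowhere vanishing top forms.

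Both are invariant under $SL_3$, and both transform by $\det^6$ under $GL_2$. These groups together act transitively over $\mathbb C$, so the ratio of the two forms is constant. The scheme has a $\mathbb Z$-point, with $(a_i,b_i)\in\{0,1\}^2$, so the constant is $\pm1$. Therefore, at every place,
$$dQ=|F|_v^3\,d\tau_v\,\frac{dg}{|\det g|_v^2}.$$
The $p$-adic formula follows, since $GL_2(\mathbb Z_p)$ has volume $(1-p^{-1})(1-p^{-2})$.

On $GL_2(\mathbb Z)\backslash GL_2(\mathbb R)$, the measure $dg/(\det g)^2$ pushes forward under $t=|\det g|$ to $\zeta(2)\,dt/t$. Since $\int_0^{\sqrt\rho}t^5dt=\rho^3/6$, we get the real formula. ∎

### 6.2 The lattices

Let $d$ be squarefree, and let $\ell\in\mathbb P^2(\mathbb Z/d)$ be a line. Let $L=L(d,\ell)$ be the lattice of conics divisible by $\ell$ modulo $d$. It has index $d^3$ in $\mathbb Z^6$.

Two independent conics with infinite intersection share a unique line. Hence, for primitive $\Pi$, the content is divisible by $d$ if and only if $\Pi\subset L(d,\ell)$ for some $\ell$, and then $\ell$ is unique.

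The scaled dual lattice is
$$L^*=dL^\vee=\{S:\ S\ell\equiv0\bmod d\}.$$
Write $s_1\le\dots\le s_6$ for its minima, so that $s_i\lambda_{7-i}(L)\asymp d$. Note that $d\mid\det S$ for all $S\in L^*$.

**Lemma 17.** *Let $s\ge1$. The number of pairs $(d,\ell)$ with $\Delta<d\le2\Delta$ for which $L^*$ contains a matrix of norm at most $s$ and of rank $3$, $2$, $1$ is respectively*
$$O\big((s\Delta)^\epsilon s^6\big),\qquad O\big((s\Delta)^\epsilon s^3\Delta\big),\qquad O\big((s\Delta)^\epsilon s^{3/2}\Delta^2\big).$$

*Proof.* We count triples $(d,\ell,S)$, first with $S$ primitive. Given $S$ and $d$, the number of $\ell$ is $O(d^\epsilon e)$, where $e$ is the product of the primes $p\mid d$ modulo which $S$ has rank one. Note that $e$ divides all $2\times2$ minors of $S$.

*Rank one.* Here $S=\pm ww^T$, so there are $O(s^{3/2})$ matrices. Each has $O(\Delta^{2+\epsilon})$ pairs $(d,\ell)$.

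*Rank two.* Let $G\ne0$ be a $2\times2$ minor of $S$. Then $\sum_d\gcd(d,G)\ll\Delta s^\epsilon$, so it suffices to show that there are $O(s^{3+\epsilon})$ matrices.

The matrix $S$ is a symmetric tensor in a primitive rank two sublattice of $\mathbb Z^3$. There are $O(u^4v^2)$ such sublattices with minima of dyadic sizes $u\le v$. In a reduced basis, the three coefficients of $S$ are $O(s/u^2)$, $O(s/uv)$ and $O(s/v^2)$. Rank two forces $uv\ll s$. So each dyadic class contains
$$\ll u^4v^2\cdot\frac{s^2}{u^3v}\Big(1+\frac s{v^2}\Big)\ll s^3$$
matrices.

*Rank three.* Now $d\mid\det S\neq 0$ has $O(s^\epsilon)$ values. It suffices to show that there are $O(s^{6+\epsilon}/E)$ pairs $(S,e)$ with $E<e\le2E$. We may assume $E\ll s^2$. Write
$$S=\begin{pmatrix}S_0&w\\w^T&b\end{pmatrix},$$
with $S_0$ of size $2\times2$. The case $\det S_0=0$ gives $O(s^{4+\epsilon})$ pairs, which is acceptable.

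Otherwise let $t$ be the greatest common divisor of $e$ and the entries of $S_0$. Given $t$, there are $O((s/t)^3)$ choices of $S_0$, and then $O(s^\epsilon)$ choices of $e\mid\det S_0$. The vector $w$ vanishes modulo $t$, and lies in the column space of $S_0$ modulo each prime dividing $e/t$. So it lies in a lattice of index at least $e$, and has $O(s+s^2/E)$ values. Finally $b$ is determined modulo $e/t$. The total is
$$\ll s^\epsilon\sum_t\frac{s^3}{t^3}\Big(s+\frac{s^2}E\Big)\Big(1+\frac{st}E\Big)\ll s^{4+\epsilon}\Big(1+\frac sE\Big)^2\ll\frac{s^{6+\epsilon}}E .$$

For a general $S$, let $g$ be the greatest common divisor of $d$ and the entries of $S$. The primitive part of $S$ has norm at most $s/g$ and annihilates $\ell$ modulo $d/g$. There are $O(g^{2+\epsilon})$ choices of $\ell$ modulo $g$. Replace $(s,\Delta)$ by $(s/g,\Delta/g)$ in the three bounds; the resulting sums over $g$ converge. ∎

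Call $(d,\ell)$ *round* if $\lambda_6(L)\le d^{1/2}B^\delta$. A pair which is not round has $s_1\ll d^{1/2}B^{-\delta}$. So Lemma 17 gives, for $\Delta\le B$,
$$\#\{(d,\ell)\text{ not round}:\Delta<d\le2\Delta\}\ll\Delta^3B^{-\delta}.\tag{7}$$

### 6.3 Skew lattices

A lattice which is not round may contain far more pencils than its covolume suggests. For instance, if $\ell$ is the reduction of a rational line of small height, it contains all the pencils with that line as a component. Lemma 15 is what prevents this for generic points.

**Proposition 18.** *Fix $E\ge1$. Consider triples $(d,\ell,\Pi)$ where $d\le B^{1-\gamma}$ is squarefree, and $\Pi\subset L(d,\ell)$ is the pencil of a generic point, with $\operatorname{covol}\Pi\le E(Bd)^{1/2}$. For all but $O_E(B^{3-\delta/7})$ of them, $(d,\ell)$ is round and $\lambda_2(\Pi)\le B^{\delta/6}\lambda_1(\Pi)$.*

*Proof.* Let $Q_1,Q_2$ be a reduced basis of $\Pi$. Restrict to dyadic ranges $d\asymp\Delta$ and $|Q_i|\asymp R_i$, with $R_1\le R_2$, and put $M=R_1R_2$. Then
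$$\Delta\ll B^{1-\gamma},\qquad M\ll(B\Delta)^{1/2}.$$
There are $O(B^\epsilon)$ such ranges. We suppress factors $B^\epsilon$ in the rest of the proof.

Put $T_i=\kappa\Delta/R_i$, for a small absolute $\kappa>0$. The pairing of $L^*$ with $L$ takes values in $d\mathbb Z$. So elements of $L^*$ of norm at most $T_1$ are orthogonal to $Q_1$, and those of norm at most $T_2$ are orthogonal to $\Pi$. Put
$$\phi(T)=\prod_i\max(1,T/s_i).$$
We use three estimates.

(i) For a given $L$, there are $\ll R_1^6\Delta^{-3}\phi(T_1)$ choices of $Q_1$. This is (L1).

(ii) For given $L$ and $Q_1$, there are $\ll R_1R_2^5\Delta^{-3}\phi(T_2)$ choices of $\Pi$. Indeed, $L$ has $\ll R_2^6\Delta^{-3}\phi(T_2)$ vectors of length $O(R_2)$, and each $\Pi$ is generated by $Q_1$ together with any of $\gg R_2/R_1$ of them.

(iii) There are $\ll R_1^6$ triples $(d,\ell,Q_1)$ in all. Indeed, $d$ divides the discriminant of $Q_1$, which is nonzero by Lemma 15(a). Since $Q_1$ is primitive, it has at most two linear factors modulo each prime.

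Let $j$ be the number of $i$ with $s_i\le T_2$. If $L$ occurs at all, then $j\le4$.

*The case $j=0$.* Here $\phi(T_2)=1$. By (ii) and (iii) the number of triples is $\ll M^6\Delta^{-3}R_1/R_2\ll B^3R_1/R_2$. This disposes of the ranges with $R_2/R_1\gg B^{\delta/6}$.

In the other ranges we need only count pairs $(d,\ell)$ which are not round. Since $\phi(T_1)\le(R_2/R_1)^6$, estimates (i), (ii) and (7) give
$$\ll M^6\Delta^{-6}(R_2/R_1)^5\cdot\Delta^3B^{-\delta}\ll B^{3-\delta/6}.$$

*The case $j=4$.* The primitive lattice $\Pi$ is determined by $L$. So there are $\ll\Delta^3\ll B^{3-3\gamma}$ triples.

*The case $1\le j\le3$.* Let $S_1,\dots,S_j$ be independent vectors realizing the first $j$ minima of $L^*$. Restrict further to a dyadic range $s_1\asymp s$. We first bound
$$U=\sum\phi(T_2)^2,$$
the sum being over the pairs $(d,\ell)$ which occur. By Lemma 15(b), $S_1$ has rank $2$ or $3$. There are three possibilities, and we apply Lemma 17 in each.

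* If $S_1$ has rank $3$, then $U\ll s^6(T_2/s)^6=T_2^6$.
* If $S_1$ has rank $2$ and $j\ge2$, then by Lemma 15(c), $L^*$ contains a nonsingular matrix of norm $O(s_2)$. Its determinant is divisible by $d$, so $s_2\gg s':=\max(s,\Delta^{1/3})$. Hence $U\ll s^3\Delta\,(T_2/s)^2(T_2/s')^4\ll T_2^6$.
* If $S_1$ has rank $2$ and $j=1$, then $U\ll s^3\Delta(T_2/s)^2\ll\Delta T_2^3$.

Consider first the lattices with $s_5\le T_1$. For these, $Q_1$ is determined by $L$ up to sign. By (ii) they give $\ll R_1R_2^5\Delta^{-3}U$ triples. In the first two possibilities this is $\ll\Delta^3$. In the third it is $\ll\Delta MR_2\ll\Delta^2M$, because $T_2\ge s_1\gg1$.

Consider next the lattices with $s_5>T_1$. For these, $\phi(T_1)\le(R_2/R_1)^4\phi(T_2)$. By (i) and (ii) they give
$$\ll M^6\Delta^{-6}(R_2/R_1)^3\,U$$
triples. In the first two possibilities this is $\ll M^3$. In the third it is $\ll M^6\Delta^{-2}R_1^{-3}$. But there $\phi(T_2)\ll T_2$, so (ii) and (iii) also give the bound $M^4\Delta^{-2}R_1^3$. The geometric mean of these two bounds is $M^5\Delta^{-2}$.

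Each of $\Delta^3$, $\Delta^2M$, $M^3$ and $M^5\Delta^{-2}$ is $\ll B^{3-\gamma/2}$. ∎

### 6.4 The main term

We introduce parameters $Y,W,P,h$, with $P,h\ge Y$. They will tend to infinity after $B$ does, in the order $h,P,W,Y$.

The quantity $\psi$ depends only on the four points in $\mathbb P^2(\mathbb C)$, so it is defined for any transverse real pencil. The real pencils with $\psi\ge1/Y$ form a compact set on which $F\neq0$. On this set, therefore, $|F(Q)|\asymp_Y\operatorname{covol}(\mathbb ZQ_1+\mathbb ZQ_2)^2$. It follows that
$$\mathcal R(\rho)=\{Q\in\mathcal D:\ \psi\ge1/Y,\ \ |F|\le\rho,\ \ |Q_2|\le W|Q_1|\}$$
lies in a ball of radius $O_Y(\rho^{1/4}W^{1/2})$. It is semialgebraic of bounded complexity. Its volume is $v(Y,W)\rho^3$, and by Lemma 16, $v(Y,W)$ increases to $\zeta(2)\tau_\infty/6$.

Put $N=\prod_{p\le P}p^{h+1}$. Call a class $Q\in V(\mathbb Z/N)$ *admissible* if, for each $p\le P$, the pair is independent modulo $p$ and $F(Q)\not\equiv0\bmod p^{h+1}$. Then $c_0=\prod_{p\le P}|F|_p^{-1}$ depends only on the class. By Lemma 16,
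$$\frac1{N^{12}}\sum_{\text{admissible}}c_0^3\ \nearrow\ \prod_{p\le P}\Big(1-\frac1p\Big)\Big(1-\frac1{p^2}\Big)\tau_p\qquad(h\to\infty).\tag{8}$$

Let $\mathcal N(W)$ count the triples $(d,\ell,Q)$ such that

* $d$ is squarefree and prime to $N$, and $(d,\ell)$ is round;
* $Q\in L(d,\ell)^2$ is admissible modulo $N$;
* $c_0d\le B^{1-\gamma}$ and $Q\in\mathcal R(Bc_0d)$.

Suppose $W\le B^{\delta/6}$. Fix $d,\ell$ and an admissible class. Since $d$ is prime to $N$, the $Q$ in question run over a translate of $(NL)^2$. By (L2) their number is
$$\frac{(Bc_0d)^3}{N^{12}d^6}\big(v(Y,W)+O_{Y,N}(B^{-\delta})\big),$$
because $W^{11/2}\lambda_6(L)/(Bd)^{1/4}\le B^{2\delta-\gamma/4}$.

Put $f(d)=\#\mathbb P^2(\mathbb Z/d)/d^3$, so that $f(p)=p^{-1}+p^{-2}+p^{-3}$. Summing over squarefree $d$ prime to $N$,
$$\sum_{d\le y}f(d)\sim\log y\ \prod_{p\le P}\Big(1-\frac1p\Big)\prod_{p>P}\Big(1-\frac1{p^4}\Big).$$
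By (7), the pairs which are not round make a negligible contribution to this sum. Combining with (8), we obtain
$$\mathcal N(W)=(\Theta+o(1))\,(1-\gamma)\frac\tau6B^3\log B,\tag{9}$$
where $\Theta=\Theta(Y,W,P,h)$ tends to $1$ in the stated order of limits. For $W=B^{\delta/6}$, the same formula holds with $v(Y,\infty)$ in place of $v(Y,W)$.

*Proof of Theorem 3. Upper bound.* By Proposition 13 we may restrict to $Y$-tame points, at a cost of $O(Y^{-1/25}B^3\log B)$. For such a point, let $Q\in\mathcal D$ be the basis of its pencil. By Lemma 14, $Q$ is admissible, and $c=c_0d$ with $d$ squarefree and prime to $N$. Moreover $\psi\ge1/Y$, and $|F|\le Bc_0d$ by (6). Hence $\operatorname{covol}\Pi\ll_{Y,N}(Bd)^{1/2}$. By Proposition 18, all but $o(B^3)$ of these points are counted by $\mathcal N(B^{\delta/6})$. Now apply (9).

*Lower bound.* Keep $W$ fixed. We remove three kinds of triples from those counted by $\mathcal N(W)$.

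First, we require that each cycle type in $S_4$ occur as the Frobenius permutation on the base points of a transverse pencil $Q\bmod p$, for some $p\le P$. This is a condition on the class modulo $N$. By Lang's theorem, each type accounts for at least $\#PGL_3(\mathbb F_p)\,\#GL_2(\mathbb F_p)/24\gg p^{12}$ pairs modulo $p$. Since $\tau_p\ll1$, these pairs carry a proportion at least $\kappa$ of the $p$-adic integral in Lemma 16, for an absolute $\kappa>0$. So the classes removed carry a proportion at most $5(1-\kappa)^{\pi(P)}$ of the sum in (8). For every remaining $Q$, the base locus over $\mathbb Q$ is transverse, and its Galois group meets every conjugacy class of $S_4$. It is therefore a generic point.

Second, we remove the $Q$ which are dependent modulo some prime $q>P$. Fix $d,\ell$ and the class modulo $N$, and use coordinates from a reduced basis of $L$. Then $Q$ lies in a product of twelve arithmetic progressions with common difference $N$. For large $B$, each progression has length at least $Z=B^{3\delta}$, and the product has $O_{Y,W}((Bc_0d)^3/N^{12}d^6)$ elements. A quadratic polynomial which is nonzero modulo $q$ vanishes modulo $q$ on a proportion $O(1/q+1/Z)$ of this product.

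If $q\mid d$, dependence forces such a polynomial to vanish, since $L\to(\mathbb Z/q)^6$ has rank three. If $q\nmid d$, it forces the vanishing modulo $q$ of two $2\times2$ minors in disjoint sets of variables. For $q\le Z$ this happens with proportion $O(q^{-2})$. To treat all $q>Z$ together, note that the first minor is zero with proportion $O(1/Z)$. Otherwise it has $O(\log B)$ prime factors, and for each such factor $q>Z$ the second minor is divisible by $q$ with proportion $O(1/Z)$. Altogether we remove a proportion
$$\ll\frac1P+\sum_{q\mid d}\frac1q+\frac{\log B}Z .$$
All primes dividing $d$ exceed $P$, and $f(q)\ll1/q$. So the middle term has mean $O(1/P)$ for the weight $f(d)$. This step costs $O_{Y,W}(P^{-1}B^3\log B)$.

Every remaining $Q$ is the basis in $\mathcal D$ of the pencil of a generic point $z$. Its content is $c(z)=c_0de$, where $e=1$ or $e>P$, and $H(z)\le B/e$ by (6). The pair $(z,e)$ determines the triple. Third, then, we remove the triples with $e>P$. By Proposition 13 their number is at most
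$$\sum_{e>P}N_4(B/e)\ll P^{-2}B^3\log B .$$

The surviving triples give distinct generic points with $H\le B$ and $c\le B^{1-\gamma}$. Apply (9) and take the limits. ∎

## 7. Fields and pencils

*Proof of Theorem 2 for $n=4$.* Divide the generic points with $H\le B$ into three ranges.

Those with $D\le B^{2-\gamma}$ number $(2-\gamma+o(1))\frac\tau6B^3\log B$, by Corollary 10.

Those with $B^{2-\gamma}<D\le B^{2+\gamma}$ number $O((\gamma\log B+1)B^3)$, with an absolute constant, by Proposition 13.

Those with $D>B^{2+\gamma}$ all have $c\le B^{1-\gamma}$, by Lemma 14. Conversely, a $Y$-tame point with $c\le B^{1-\gamma}$ has $D\ge B^{2+\gamma}/Y^2$. So by Proposition 13, the number of points with $c\le B^{1-\gamma}$ and $D\le B^{2+\gamma}$ is
$$\ll B^3\log Y+Y^{-1/25}B^3\log B .$$
Since $Y$ is arbitrary, this number is $o(B^3\log B)$. By Theorem 3, the third range therefore contains $(1-\gamma+o(1))\frac\tau6B^3\log B$ points.

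Adding up and letting $\gamma\to0$ gives $N_4(B)\sim\frac\tau2B^3\log B$. This is (1) with $\mu=3/2$. ∎

**Remark 19.** In both cases the discriminants which contribute run up to $B^{2\mu}$, and the points are spread over them with constant density $\frac\tau6B^3$ in $\log D$. This is how the slope of the effective cone enters the count. For $n=5$ the slope is $\mu=2$, so one expects contributions up to $D=B^4$. We do not know how to treat that whole range.
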